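# Almost Lie groups and almost symmetric spaces with universal pinching constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega$ be a coframe on a closed manifold $P$ with values in a compact semisimple Lie algebra $\mathfrak g$. Min-Oo and Ruh proved that if $\omega$ satisfies the Maurer–Cartan equation up to an error bounded by a constant depending on $\mathfrak g$, then $P$ is a quotient of the corresponding Lie group. We remove the dependence on $\mathfrak g$: it suffices that the error be at most $1/25$ of the Lie bracket in a natural operator norm. In the supremum norm, the optimal constant has order exactly $(\dim\mathfrak g)^{-1/2}$. For Cartan connections modelled on an irreducible compact symmetric space of rank $r$, we obtain the pinching constant $1/(50\sqrt r)$, regardless of the dimension. The power of $r$ is optimal. For $\mathfrak g=\mathbb R^n$, the same method shows that $P$ is a nilmanifold whenever $|d\omega|\operatorname{diam}P\le c/\sqrt n$.

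**Notation.** Manifolds are smooth, and closed manifolds are connected. The letter $\mathfrak g$ denotes an $n$-dimensional real Lie algebra with an invariant inner product and an orthonormal basis $e_1,\dots,e_n$. It is either compact semisimple, with minus the Killing form as the inner product, or abelian. We put $\chi=1$ in the first case and $\chi=0$ in the second, so that $\sum_i\operatorname{ad}_{e_i}^2=-\chi$. A bilinear map $\alpha\colon\mathfrak g\times\mathfrak g\to\mathfrak g$ is identified with the trilinear form $\langle\alpha(X,Y),Z\rangle$. For a multilinear form, $|\alpha|$ is the Euclidean (Hilbert–Schmidt) norm, and $|\alpha|_\vee$ is the maximum on unit vectors.

## 1. Motivation: When is a parallelized manifold a group?

A pinching theorem recognizes a model space from curvature that is only approximately right. One wants to know how large an error is allowed, and especially whether the tolerance shrinks as the dimension grows. For spheres it does not. Dimension-independent constants were found by Sugimoto, Shiohama and Karcher [SSK] and by Ruh [R71], extended to group actions in [GKR], and made optimal by Brendle and Schoen [BS]. We study the same question for compact Lie groups and symmetric spaces of any rank.

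### 1.1 Coframes and the Maurer–Cartan equation

A *coframe* on $P$ is a $\mathfrak g$-valued 1-form $\omega$ that is bijective on each tangent space. It defines a Riemannian metric and vector fields $E_X=\omega^{-1}(X)$. Its *curvature* is the tensor-valued function
$$\Omega(X,Y)=d\omega(E_X,E_Y)+[X,Y]\qquad(X,Y\in\mathfrak g).$$
Equivalently,
$$[E_X,E_Y]=E_{[X,Y]-\Omega(X,Y)}.\tag{1.1}$$
The equation $\Omega=0$ is solved by the Maurer–Cartan form $\theta=g^{-1}dg$ of the simply connected group $G$ with Lie algebra $\mathfrak g$. There is a classical converse, valid for every Lie algebra [Sha, Theorem 3.8.7]. If $P$ is closed and $\Omega=0$, then $(P,\omega)\cong(\Gamma\backslash G,\theta)$ for a discrete subgroup $\Gamma$. In the compact semisimple case, $G$ is compact and $\Gamma$ is finite.

### 1.2 Approximate solutions

The comparison of manifolds with general symmetric spaces goes back to Rauch [Ra]; see also Cheeger [Ch]. Min-Oo and Ruh [MR79] formulated it in terms of coframes. For compact semisimple $\mathfrak g$, they proved that $P$ is diffeomorphic to some $\Gamma\backslash G$ if $\Omega$ is sufficiently small. They also obtained a comparison theorem for irreducible compact symmetric spaces. These results are surveyed in [R85, Mi].

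The constants in those theorems are allowed to depend on the model. To the best of my knowledge, it has remained open whether they can be chosen uniformly, and what their true size is. Let $A(\mathfrak g)$ be the supremum of all $\varepsilon$ such that every closed manifold with a coframe satisfying $|\Omega|_\vee\le\varepsilon$ is diffeomorphic to some $\Gamma\backslash G$. The following example limits what can be expected.

**Example 1.1.** Let $\mathfrak g$ be compact semisimple, and let $a$ be a unit vector that generates a circle $C\subset G$. The function $v(g)=\operatorname{Ad}_g^{-1}a$ satisfies $dv+[\theta,v]=0$. On $G\times\mathbb R/\mathbb Z$, with last coordinate $\tau$, consider the form
$$\omega=\theta+\bigl(d\tau-\langle v,\theta\rangle\bigr)v.$$
It is invariant under left multiplication by $C$, and its kernel is the tangent line to the $C$-orbit. So it descends to a coframe on $P=(C\backslash G)\times\mathbb R/\mathbb Z$. This manifold has infinite fundamental group, and therefore is not covered by $G$. The curvature form is $-d\langle v,\theta\rangle\,v$, that is,
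$$\Omega(X,Y)=-\langle v,[X,Y]\rangle\,v,\qquad |\Omega|_\vee=\|\operatorname{ad}_a\|_{\rm op}.$$
Now take $a=\delta/|\delta|$, where $\delta$ is half the sum of the positive roots. This vector generates a circle because its direction is rational. The Freudenthal–de Vries formula gives $|\delta|^2=n/24$. The highest root $\alpha$ of each simple ideal satisfies $\langle\alpha,\alpha+2\delta\rangle=1$, so $\|\operatorname{ad}_\delta\|_{\rm op}<1/2$. Thus,
$$|\Omega|_\vee\le\sqrt{6/n}.\tag{1.2}$$

We will see that this example is the worst possible, up to a constant factor.

## 2. Main theorem on almost Lie groups and the proof strategy

**Definition 2.1.** For a trilinear form $\alpha$ on $\mathfrak g$, let
$$\|\alpha\|=\max_{|X|=1}\ \max\bigl\{|\alpha(X,\cdot,\cdot)|,\ |\alpha(\cdot,X,\cdot)|,\ |\alpha(\cdot,\cdot,X)|\bigr\}.$$

This is the largest of the three operator norms of $\alpha$ regarded as a map $\mathfrak g\to\mathfrak g\otimes\mathfrak g$. We have $\|\alpha\|\le|\alpha|$ and $|\alpha|_\vee\le\|\alpha\|\le\sqrt n\,|\alpha|_\vee$. By the definition of the Killing form, the bracket of every compact semisimple algebra has norm exactly $1$. So $\|\Omega\|$ measures the relative error in (1.1).

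**Theorem 2.2.** *Let $\mathfrak g$ be compact semisimple, and let $\omega$ be a coframe on a closed manifold $P$ such that $\|\Omega\|\le1/25$ everywhere. Then $\omega$ can be deformed through coframes to one with zero curvature. In particular, $P$ is diffeomorphic to $\Gamma\backslash G$ for a finite subgroup $\Gamma\subset G$.*

For no $\mathfrak g$ can $1/25$ be replaced with $1$. Indeed, for a closed coframe on the torus, $\Omega$ is the bracket itself. Combining the theorem with (1.2), we determine the Min-Oo–Ruh constant up to an absolute factor.

**Corollary 2.3.** *For every compact semisimple Lie algebra $\mathfrak g$ of dimension $n$,*
$$\frac1{25\sqrt n}\le A(\mathfrak g)\le\frac{\sqrt6}{\sqrt n}.$$

Next, let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the decomposition associated with an irreducible symmetric space of compact type, and let $\sigma$ be its involution. Let $K\subset\operatorname{Aut}\mathfrak g$ be a closed subgroup that commutes with $\sigma$ and has Lie algebra $\operatorname{ad}\mathfrak k$.

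A *Cartan connection* on a principal $K$-bundle $P\to M$ is a $K$-equivariant coframe such that $\omega(Y^\#)=Y$ for the vector fields $Y^\#$, $Y\in\mathfrak k$, that generate the action. It amounts to a $K$-structure on $M$ with a compatible connection. The curvature $\Omega$ vanishes if either argument is in $\mathfrak k$. Its $\mathfrak p$-component is the torsion of the connection. Its $\mathfrak k$-component is the difference between the curvature of the connection and that of the model.

Let $\kappa$ be the maximum of $|[X,Y]|$ over unit vectors $X,Y\in\mathfrak p$. Thus, $\kappa^2$ is the largest sectional curvature of the model.

**Theorem 2.4.** *Suppose that a closed manifold $M$ has a Cartan connection modelled on an irreducible compact symmetric space of rank $r$, and that*
$$|\Omega(X,Y)|\le\frac{\kappa}{50\sqrt r}\,|X|\,|Y|\qquad(X,Y\in\mathfrak p).\tag{2.1}$$
*Then $M$ is diffeomorphic to a quotient of the simply connected model by a finite group of isometries. The conclusion also holds under the weaker hypothesis $\|\Omega\|\le1/25$. For each $r$, the statement becomes false if $1/50$ in (2.1) is replaced with $7$.*

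For example, one constant serves all complex Grassmannians of a given rank. Note that (2.1) measures curvature transformations in the Euclidean norm of $\mathfrak k$. For the sphere this is more restrictive than sectional pinching, and nothing new is claimed in that case.

The abelian model has no scale of its own, so the diameter enters the hypothesis. Ghanaat [Gh89] proved that a coframe with $|d\omega|\operatorname{diam}P<\varepsilon(n)$ makes $P$ a nilmanifold. This is the case of trivial holonomy in his extension [Gh91] of the almost flat manifold theorem of Gromov and Ruh [Gr, R82]. I do not know of an earlier polynomial bound for $\varepsilon(n)$.

**Theorem 2.5.** *There is an absolute constant $c>0$ with the following property. If a closed manifold $P$ has a coframe with values in $\mathbb R^n$ such that $\max|d\omega|_\vee\cdot\operatorname{diam}P\le c/\sqrt n$, then $P$ is diffeomorphic to the quotient of a simply connected nilpotent Lie group by a lattice.*

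Here is an informal outline of the proofs. The Bianchi identity says that $\Omega$ is almost a 2-cocycle, and a compact semisimple group has no real cohomology in degree 2. One would therefore like to correct $\omega$ by a primitive of $\Omega$ and repeat. The difficulty is to keep the dimension out of the estimates. Elliptic constants depend on it, and each summation over a basis threatens to cost a power of $n$.

We make the corrections continuously, using a version of the heat flow for Cartan connections introduced by Min-Oo and Ruh [MR86, Mi]. Three facts make the estimates uniform.

1. In the moving coframe, all terms containing the divergence of $\Omega$ cancel from the evolution of $\Omega$. These terms involve traces, which cannot be bounded independently of $n$.
2. The remaining algebraic terms are contractions under which $\|\cdot\|$ is submultiplicative.
3. Each remaining gradient term acts on one slot of the tensor. It can be absorbed by varying the corresponding test vector in the maximum principle. This device is borrowed from Andrews' refinement [An] of Hamilton's tensor maximum principle [Ha].

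The outcome is the inequality $m'\le-\frac14m+\frac{11}2m^2+\frac{25}4m^3$ for $m=\max\|\Omega\|$. It contains no information about $\mathfrak g$ at all.

## 3. Some analytic tools

The norm $\|\cdot\|$ is invariant under permutations of the three slots. Composing one slot with an operator multiplies it by at most the operator norm. We need two further elementary bounds; more general contractions are studied in [MS].

**Lemma 3.1.** *For trilinear forms $\alpha,\beta,\gamma$, the following hold.*

1. *The bilinear form $\sum_{i,j}\alpha(X,e_i,e_j)\beta(Y,e_i,e_j)$ has operator norm at most $\|\alpha\|\|\beta\|$.*
2. *The trilinear form $\tau(X,Y,Z)=\sum_{i,j,k}\alpha(X,e_i,e_j)\beta(Y,e_j,e_k)\gamma(Z,e_k,e_i)$ satisfies $\|\tau\|\le\|\alpha\|\|\beta\|\|\gamma\|$.*

*Proof.* Part 1 is the Cauchy–Schwarz inequality. For part 2, write $\tau(X,Y,Z)=\operatorname{tr}(\alpha_X\beta_Y\gamma_Z)$, where $\alpha_X$ is the matrix of $\alpha(X,\cdot,\cdot)$. The definition of the norm implies $\sum_k\operatorname{tr}(T\gamma_{e_k})^2\le\|\gamma\|^2|T|^2$ for any matrix $T$. It also implies $\sum_j\beta_{e_j}\beta_{e_j}^{\mathsf T}\le\|\beta\|^2$. Hence,
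$$|\tau(X,\cdot,\cdot)|^2\le\|\gamma\|^2\sum_j|\alpha_X\beta_{e_j}|^2\le\|\gamma\|^2\|\beta\|^2\|\alpha\|^2|X|^2.$$
The other slots follow by cyclic symmetry. ∎

Now fix a coframe on $P$, and write $E_i=E_{e_i}$. Let $U_1,\dots,U_k$ be Euclidean spaces, with $k\ge2$. Suppose that functions with values in each $U_s$ have covariant derivatives of the form $\nabla_i=E_i+(\text{a constant skew operator})$. These extend to multilinear forms by the product rule. Put $\Delta=\sum_i\nabla_i\nabla_i$.

**Lemma 3.2.** *Let $\alpha$ be a smooth function on $P$ with values in multilinear forms on $U_1\times\dots\times U_k$. Suppose that $h=\max_P|\alpha|_\vee$ is attained as $\alpha(x_1,\dots,x_k)$ at a point $p$, with unit vectors $x_s$. Then at $p$, for arbitrary vectors $a_i^s\in U_s$,*
$$(\Delta\alpha)(x_1,\dots,x_k)+2\sum_{i,s}(\nabla_i\alpha)(x_1,\dots,a_i^s,\dots,x_k)\le(k-1)\,h\sum_i\Bigl(\sum_s|a_i^s|\Bigr)^2.$$

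*Proof.* Extend each $x_s$ to a function near $p$ such that $\nabla_ix_s=a_i^s$ and $\Delta x_s=0$ at $p$. The function
$$f=\alpha(x_1,\dots,x_k)-\frac hk\sum_s|x_s|^k$$
is nonpositive and vanishes at $p$. Hence $\sum_iE_i^2f\le0$ at $p$.

The Laplacian of the first term consists of the left-hand side of the lemma and terms with $a_i^s,a_i^{s'}$ in two different slots. The latter total at least $-h\sum_i\sum_{s\ne s'}|a_i^s||a_i^{s'}|$. Also,
$$\tfrac1k\Delta|x_s|^k=\sum_i\bigl(|a_i^s|^2+(k-2)\langle a_i^s,x_s\rangle^2\bigr)\le(k-1)\sum_i|a_i^s|^2.$$
The claim follows. ∎

We will repeatedly use a standard fact [Ha]. The maximum of a smooth time-dependent function over a compact set is locally Lipschitz in time. Wherever it is differentiable, its derivative equals the time derivative of the function at any maximizing point. Differential inequalities for such maxima are understood almost everywhere.

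## 4. The flow of coframes

### 4.1 Covariant derivatives

For a function $\alpha$ on $P$ with values in multilinear maps $\mathfrak g^k\to\mathfrak g$, define
$$(\nabla_X\alpha)(Y_1,\dots,Y_k)=(E_X\alpha)(Y_1,\dots,Y_k)+[X,\alpha(Y_1,\dots,Y_k)]-\tfrac12\sum_s\alpha(\dots,[X,Y_s],\dots).$$
This derivative has the form required in Lemma 3.2, and it commutes with traces over two arguments. We regard $X$ as an additional argument of $\nabla\alpha$. Thus $\nabla^2_{X,W}=\nabla_X\nabla_W-\frac12\nabla_{[X,W]}$ and $\Delta=\sum_i\nabla^2_{e_i,e_i}$.

The Jacobi identity for the vector fields in (1.1) gives the Bianchi identity
$$\sum_{\rm cyc}(\nabla_X\Omega)(Y,Z)+B(X,Y,Z)=0,\qquad B(X,Y,Z)=\sum_{\rm cyc}\Omega(\Omega(X,Y),Z).\tag{4.1}$$
Equation (1.1) also gives, with $Z=\frac12\Omega(X,W)-\frac14[X,W]$,
$$\begin{aligned}\bigl((\nabla^2_{X,W}-\nabla^2_{W,X})\alpha\bigr)(U,V)={}&-(\nabla_{\Omega(X,W)}\alpha)(U,V)+[\Omega(X,W),\alpha(U,V)]\\&-\alpha([Z,U],V)-\alpha(U,[Z,V]).\end{aligned}\tag{4.2}$$
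Values and arguments are differentiated differently. Consequently, the derivative of the tensor $\Omega(\Omega(U,V),Y)$ in the direction $W$ is
$$(\nabla_W\Omega)(\Omega(U,V),Y)+\Omega\bigl((\nabla_W\Omega)(U,V)-\tfrac12[W,\Omega(U,V)],\,Y\bigr).\tag{4.3}$$

### 4.2 Evolution of the curvature

The flow is defined by
$$\partial_t\omega=S\omega,\qquad SY=\sum_i(\nabla_i\Omega)(e_i,Y).\tag{4.4}$$
We introduce the following operators on $\mathfrak g$:
$$\Omega_iX=\Omega(e_i,X),\qquad\langle\Omega^iX,Y\rangle=\Omega(X,Y,e_i),\qquad A_i=\Omega_i-\Omega^i,$$
$$\mathsf MX=\sum_i[e_i,\Omega_iX],\qquad\mathsf NX=\sum_i\Omega_i[X,e_i].$$
For a trilinear form $\alpha$, put
$$(\mathcal A_i\alpha)(X,Y,Z)=\alpha(A_iX,Y,Z)+\alpha(X,A_iY,Z)-\alpha(X,Y,\Omega_i^{\mathsf T}Z).$$

**Proposition 4.1.** *Under the flow (4.4),*
$$\partial_t\Omega=\Delta\Omega+\sum_i\mathcal A_i\nabla_i\Omega-\frac\chi2\,\Omega+\frac14\,\mathsf N[\cdot,\cdot]+Q,\tag{4.5}$$
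*where*
$$\begin{aligned}Q(X,Y)={}&-2\sum_i[\Omega_iX,\Omega_iY]+\tfrac12\sum_i\Omega_i\bigl([\Omega_iX,Y]+[X,\Omega_iY]\bigr)\\&-\Omega(\mathsf MX,Y)-\Omega(X,\mathsf MY)-\tfrac12\mathsf N\,\Omega(X,Y).\end{aligned}$$

*Proof.* We have $\partial_tE_X=-E_{SX}$. Differentiating the definition of $\Omega$ and using (1.1), we get
$$\partial_t\Omega(X,Y)=(\nabla_XS)Y-(\nabla_YS)X+S\Omega(X,Y)-\Omega(SX,Y)-\Omega(X,SY).\tag{4.6}$$
Here $(\nabla_XS)Y=\sum_i(\nabla^2_{X,e_i}\Omega)(e_i,Y)$. Reversing the order of differentiation, we write $(\nabla_XS)Y-(\nabla_YS)X=\mathrm I+\mathrm{II}$, where
$$\mathrm I=\sum_i\bigl((\nabla^2_{e_i,X}\Omega)(e_i,Y)-(\nabla^2_{e_i,Y}\Omega)(e_i,X)\bigr)$$
and $\mathrm{II}$ collects the commutators.

The divergence of (4.1) shows that $\mathrm I=(\Delta\Omega)(X,Y)+\sum_i(\nabla_iB)(e_i,X,Y)$. Applying (4.3) to the three terms of $B$, we obtain
$$\begin{aligned}\mathrm I={}&(\Delta\Omega)(X,Y)+\sum_i\Bigl((\nabla_i\Omega)(\Omega_iX,Y)+(\nabla_i\Omega)(X,\Omega_iY)-\Omega_i(\nabla_i\Omega)(X,Y)\Bigr)\\&+\Omega(SX,Y)+\Omega(X,SY)-S\Omega(X,Y)\\&-\tfrac12\bigl(\Omega(\mathsf MX,Y)+\Omega(X,\mathsf MY)+\mathsf N\,\Omega(X,Y)\bigr).\end{aligned}$$
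The middle line cancels the last three terms of (4.6).

To compute $\mathrm{II}$, we use (4.2) with $W=U=e_i$ and $V=Y$, sum over $i$, and subtract the same expression with $X$ and $Y$ exchanged. The identities $\sum_i[[X,e_i],e_i]=-\chi X$ and $[[X,e_i],Y]-[[Y,e_i],X]=[[X,Y],e_i]$ give
$$\begin{aligned}\mathrm{II}={}&-\sum_i\Bigl((\nabla_i\Omega)(\Omega^iX,Y)+(\nabla_i\Omega)(X,\Omega^iY)\Bigr)-2\sum_i[\Omega_iX,\Omega_iY]\\&-\tfrac12\Omega(\mathsf MX,Y)-\tfrac12\Omega(X,\mathsf MY)-\tfrac\chi2\Omega(X,Y)\\&+\tfrac12\sum_i\Omega_i\bigl([\Omega_iX,Y]+[X,\Omega_iY]\bigr)+\tfrac14\mathsf N[X,Y].\end{aligned}$$
Substitution in (4.6) yields (4.5). ∎

As a check, take $\chi=1$ and $\omega=\theta/(1-w)$ for a constant $w$, so that $\Omega=w[\cdot,\cdot]$. Both (4.4) and (4.5) reduce to $w'=-w(1-w)/2$.

### 4.3 Existence and convergence

The next statement is qualitative. Constants in its proof may depend on everything except time.

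**Proposition 4.2.** *Every coframe on a closed manifold is the initial value of a solution of (4.4) on a maximal interval $[0,T)$. If a compact Lie group acts on $P$ and by orthogonal automorphisms on $\mathfrak g$, and the initial coframe is equivariant, then the solution can be chosen equivariant. Moreover:*

1. *If $\Omega$ remains bounded, then $T=\infty$.*
2. *Suppose also that $\Omega$ converges uniformly and exponentially fast to a constant tensor $\Omega_\infty$, with $\Omega_\infty=0$ if $\chi=1$. Then $\omega_t$ converges smoothly to a coframe with curvature $\Omega_\infty$.*

*Proof.* We start with DeTurck's argument [DT]. In local coordinates, (4.4) reads
$$\partial_t\omega_c=g^{ab}(\partial_a\partial_b\omega_c-\partial_a\partial_c\omega_b)+\text{terms of lower order},$$
where $g$ is the metric defined by $\omega$. Fix an invariant torsion-free connection $D$ on $P$, and let $V=E_\xi$ with $\xi=g^{ab}D_a\omega_b$. Adding the Lie derivative $\mathcal L_V\omega=d\xi+\iota_Vd\omega$ to the right-hand side cancels the second term.

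The resulting quasilinear system is strictly parabolic with scalar symbol. It has a unique short-time solution, which is therefore equivariant. Its pullback by the flow of $-V$ solves (4.4). A maximal equivariant solution exists by Zorn's lemma.

Suppose that $\Omega$ is bounded. We estimate its derivatives by Shi's method [Shi]. Let $u_k$ be the array of all $E_{i_1}\cdots E_{i_k}\Omega$, and put $\Box=\partial_t-\sum_iE_i^2$. Let $*$ denote bilinear expressions with constant coefficients. By (1.1),
$$[\Box,E_X]=(1+u_0)*EE+(u_0+u_1)*E.$$
Starting from (4.5), it follows by induction that $\Box u_k$ is a sum of terms linear in $u_j$, with $j\le k+1$, and terms $u_i*u_j$, with $i+j\le k+1$. In particular,
$$\Box|u_0|^2\le-|u_1|^2+C,\qquad\Box|u_1|^2\le-|u_2|^2+C(|u_1|^3+1).$$

Put $\varphi=(b+|u_0|^2)|u_1|^2$, where $b>32\sup|u_0|^2$. The cross term in $\Box\varphi$ is at most
$$8|u_0||u_1|^2|u_2|\le\tfrac12|u_1|^4+32|u_0|^2|u_2|^2.$$
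Hence $\Box\varphi\le-\frac14|u_1|^4+C$, and $u_1$ is bounded. For $k\ge2$, once the lower derivatives are bounded, we have $\Box|u_k|^2\le-|u_{k+1}|^2+C(|u_k|^2+1)$. So $\Box(|u_k|^2+b|u_{k-1}|^2)\le-|u_k|^2+C$ for large $b$. Thus all $u_k$ are bounded on $[0,T)$.

In case 2, we apply the inequality $\sup|E_if|^2\le4\sup|f|\sup|E_i^2f|$ to $f=\Omega-\Omega_\infty$, and then successively to its derivatives. All $u_k$ with $k\ge1$ decay exponentially.

Therefore, both when $T<\infty$ and in case 2, the supremum of each frame derivative of $S$, including $S$ itself, is integrable over $[0,T)$. Write $\omega_t=F_t\omega_0$, so that $\partial_tF=SF$. Then $F$ and $F^{-1}$ converge uniformly.

The initial frame is $E^0_X=E_{FX}$. So a derivative of $S$ of order $k$ in that frame involves frame derivatives of $S$ and $E^0$-derivatives of $F$ of order less than $k$. Induction and Gronwall's inequality show that $F$ converges in $C^\infty$. This proves part 2. If $T<\infty$, the flow can be restarted from the limit, contradicting maximality. ∎

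## 5. Proof of the main theorem

**Proposition 5.1.** *Let $\mathfrak g$ be compact semisimple, and put $m(t)=\max_P\|\Omega\|$. If $m(0)\le1/25$, then the flow exists for all time, and*
$$m(t)\le\frac1{23+2e^{t/4}}.\tag{5.1}$$

*Proof.* We first bound the algebraic terms in (4.5). By part 1 of Lemma 3.1, the operators $\mathsf M$ and $\mathsf N$ have norm at most $m$. Hence $\|\mathsf N[\cdot,\cdot]\|\le m$. The terms in the first line of the formula for $Q$ have the shape considered in part 2 of that lemma, with one bracket and two copies of $\Omega$. Therefore,
$$\|Q\|\le\bigl(2+1+1+1+\tfrac12\bigr)m^2=\tfrac{11}2m^2.$$

At a given time, the maximum $m$ is attained as $\Omega(x,\xi)$ at some point. Here $x\in\mathfrak g$ is a unit vector in one slot, and $\xi\in\mathfrak g\otimes\mathfrak g$ is a unit tensor in the other two. We regard $\Omega$ as a bilinear form on $\mathfrak g\times(\mathfrak g\otimes\mathfrak g)$.

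The operator $\mathcal A_i$ acts on the three slots by $A_i$, $A_i$ and $-\Omega_i^{\mathsf T}$. Let $2a_i$ be the result of applying the appropriate one to $x$. Let $2\eta_i$ be the result of applying the sum of the other two to $\xi$. Then
$$(\mathcal A_i\nabla_i\Omega)(x,\xi)=2(\nabla_i\Omega)(a_i,\xi)+2(\nabla_i\Omega)(x,\eta_i).$$

By Definition 2.1, we have $\sum_i|A_iX|^2\le4m^2|X|^2$ and $\sum_i|\Omega_i^{\mathsf T}X|^2\le m^2|X|^2$. The same bounds hold when these operators act on one factor of $\mathfrak g\otimes\mathfrak g$. By Minkowski's inequality,
$$\sum_i(|a_i|+|\eta_i|)^2\le\tfrac14(2m+2m+m)^2.$$
Lemma 3.2 with $k=2$ now bounds the first two terms of (4.5), evaluated on $(x,\xi)$, by $\frac{25}4m^3$. Altogether,
$$m'\le-\tfrac12m+\tfrac14m+\tfrac{11}2m^2+\tfrac{25}4m^3.$$

For $m\le1/25$, the right-hand side is at most $-\frac14m(1-23m)$, which is negative for $0<m\le1/25$. So $m$ never exceeds $1/25$, and comparison with the corresponding differential equation gives (5.1). The flow exists for all time by Proposition 4.2. ∎

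*Proof of Theorem 2.2.* By (5.1) and Proposition 4.2, the flow converges smoothly to a coframe with zero curvature. The classical result recalled in Section 1.1 identifies $P$ with $\Gamma\backslash G$. ∎

## 6. Almost symmetric spaces

The flow preserves equivariance, but it need not preserve the condition $\omega(Y^\#)=Y$. A priori, $K$ could act on the limit $\Gamma\backslash G$ from both sides. We first show that the action on the left is small, and then that it is trivial.

Throughout this section, $\omega_0$ is a Cartan connection with $\|\Omega\|\le1/25$. We may assume that $P$ is connected, by passing to a component and replacing $K$ with its stabilizer. Let $\omega_t$ be an equivariant solution of (4.4), and identify $(P,\omega_\infty)$ with $(\Gamma\backslash G,\theta)$.

**Lemma 6.1.** *There is a homomorphism $\rho\colon\mathfrak k\to\mathfrak g$ with $|\rho Y|\le\frac27|Y|$ such that $\exp Y\in K$ acts by*
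$$\Gamma g\mapsto\Gamma\exp(-\rho Y)\,g\exp Y.$$

*Proof.* Fix $Y\in\mathfrak k$, and put $y=\omega_t(Y^\#)$ and $s=y-Y$. Equivariance means that $\mathcal L_{Y^\#}\omega=-[Y,\omega]$. By Cartan's formula for the Lie derivative, this is equivalent to
$$\nabla_Xs=E_Xs+[X,s]=\Omega(X,y).\tag{6.1}$$
Taking the divergence, and using $E_iy=\Omega_iy-[e_i,s]$, we find
$$\Delta s=Sy+\sum_i\Omega_i\bigl(E_iy+\tfrac12[e_i,y]\bigr)=Sy+\sum_i\Omega_i^2y-\tfrac12\mathsf N(Y-s).$$
On the other hand, $\partial_ts=Sy$. The operator $\sum_i\Omega_i^2$ has norm at most $m^2$ by Lemma 3.1. Hence $f(t)=\max_P|s|$ satisfies
$$f'\le\bigl(m^2+\tfrac12m\bigr)(|Y|+f),\qquad f(0)=0.$$
By (5.1),
$$\int_0^\infty\bigl(m^2+\tfrac12m\bigr)dt\le\frac{27}{50}\cdot\frac4{23}\ln\frac{25}2<\frac14.$$
Therefore $f\le(e^{1/4}-1)|Y|\le\frac27|Y|$.

In the limit, (6.1) says that $\operatorname{Ad}_g s(\Gamma g)$ is constant on $G$. Denote this constant by $-\rho Y$. Then $Y^\#$ lifts to the vector field $g\mapsto gY-(\rho Y)g$, whose flow is as stated. Left-invariant and right-invariant fields commute, and $Y\mapsto Y^\#$ preserves brackets. It follows that $\rho$ preserves brackets. ∎

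The next lemma uses standard structure theory [He]. The algebra $\mathfrak g$ is simple or a sum of two isomorphic simple algebras. If $\mathfrak t_0$ is maximal abelian in $\mathfrak k$, then its centralizer $\mathfrak t$ is a $\sigma$-invariant maximal abelian subalgebra of $\mathfrak g$, with fixed subspace $\mathfrak t_0$. If $\mathfrak k$ is not semisimple, then its center is one-dimensional, $\mathfrak g$ is simple, and $\mathfrak t_0=\mathfrak t$.

**Lemma 6.2.** *The homomorphism $\rho$ is zero.*

*Proof.* Let $\ell$ be the largest length of a root of $\mathfrak g$. Every root $\alpha$ satisfies $|\alpha|\ge\ell/\sqrt3$. A root $\beta$ of $\mathfrak k$ is the restriction to $\mathfrak t_0$ of some $\alpha$, so $\beta=(\alpha+\sigma\alpha)/2$. The roots $\alpha$ and $\sigma\alpha$ have equal length and are not opposite. The angle between them is therefore at most $2\pi/3$, and $|\beta|\ge\ell/\sqrt{12}$.

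Suppose that $\rho$ is nonzero, and hence injective, on a simple ideal of $\mathfrak k$. Take a root $\beta$ of that ideal, and let $H=2\beta/|\beta|^2$. Then $\operatorname{ad}_{\rho H}$ has the eigenvalue $2i$, so
$$2\le\ell\,|\rho H|\le\frac27\cdot\frac{2\ell}{|\beta|}\le\frac{4\sqrt{12}}7<2.$$
This contradiction shows that $\rho$ vanishes on $[\mathfrak k,\mathfrak k]$.

If $\rho\ne0$, then $\mathfrak k$ has a center, and $\mathfrak t_0=\mathfrak t$. On $\mathfrak t$ we have $\rho Y=\lambda(Y)a$, with a nonzero functional $\lambda$ and a nonzero $a\in\mathfrak g$. Choose $g$ such that $a'=\operatorname{Ad}_g^{-1}a\in\mathfrak t$. For $Y\in\mathfrak t$, the element $\exp Y\in K$ takes $\Gamma g$ to $\Gamma g\exp(Y-\lambda(Y)a')$.

Let $L$ be the kernel of $\exp\colon\mathfrak t\to K$. Since $K$ acts freely, the linear map $Y\mapsto Y-\lambda(Y)a'$ carries $L$ onto
$$L_g=\{X\in\mathfrak t:\ g\exp(X)g^{-1}\in\Gamma\}.$$
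The determinant of this map is $1-\lambda(a')$, which is positive by Lemma 6.1.

Multiplying $g$ on the right by an element of the normalizer of $\mathfrak t$ applies a Weyl group element $w$ to both $a'$ and $L_g$. This does not change the covolume of $L_g$. Hence $\lambda(wa')$ does not depend on $w$, and averaging over $w$ shows that it is zero. But $\mathfrak g$ is simple, so the Weyl orbit of $a'$ spans $\mathfrak t$. Thus $\lambda=0$, a contradiction. ∎

*Proof of Theorem 2.4.* Suppose first that $\|\Omega\|\le1/25$. By the two lemmas, $\omega_\infty$ is a flat Cartan connection on the original bundle. Its $\mathfrak p$-component defines a metric on $M$, and its $\mathfrak k$-component is the Levi-Civita connection. The curvature tensor is parallel and equal to that of the model. Since $M$ is closed, it is isometrically covered by the simply connected model.

We now check that (2.1) implies $\|\Omega\|\le1/25$. Let $d=\dim\mathfrak p$. The tensor $\Omega$ vanishes when either argument is in $\mathfrak k$. So every bilinear form in Definition 2.1 has rank at most $d$, and $\|\Omega\|\le\sqrt d\,|\Omega|_\vee$.

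Let $\alpha$ run over the positive restricted roots, with multiplicities $m_\alpha$. For $H$ in a maximal abelian subspace of $\mathfrak p$, we have $|H|^2=2\sum m_\alpha\alpha(H)^2$. Therefore,
$$2\sum m_\alpha|\alpha|^2=r,\qquad\sum m_\alpha=d-r\ge d/2.$$
Every vector in $\mathfrak p$ is conjugate to such an $H$, so $\kappa\le\max|\alpha|$. The restricted root system is irreducible, so its root lengths differ by at most a factor of $2$. It follows that $\kappa^2\le4r/d$. Hence (2.1) gives $|\Omega|_\vee\le1/(25\sqrt d)$, as required.

For the last assertion, take the model $\mathrm{SU}(r+1)$. Here $\mathfrak g=\mathfrak h\oplus\mathfrak h$ with $\mathfrak h=\mathfrak{su}(r+1)$, the subalgebra $\mathfrak k$ is diagonal, and $\kappa^2=1/(2r+2)$. Let $M$ be the manifold of Example 1.1 for $\mathfrak h$, with its coframe $\omega$ and curvature $\Omega$.

The form $(\omega,0)$ extends equivariantly to a Cartan connection on $M\times K$. Its $\mathfrak p$-component is $(\omega/2,-\omega/2)$, and its curvature form is $(\Omega,0)$. By (1.2), the supremum norm of this curvature is at most
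$$2\sqrt{\frac6{r(r+2)}}<\frac{7\kappa}{\sqrt r}.$$
But $M$ has infinite fundamental group. ∎

## 7. The abelian model

In this section the bracket is zero. Then $\nabla=E$, and (4.5) reduces to
$$\Box\Omega=\sum_i\mathcal A_iE_i\Omega,\qquad\Box=\partial_t-\sum_iE_i^2.\tag{7.1}$$
There is no damping term. Instead, the diameter bound forces $\Omega$ to become constant, and the limiting constant defines a Lie algebra.

### 7.1 A gradient estimate

Put $\Theta_j=E_j\Omega$ and $\varepsilon(t)=\max_P|\Omega|_\vee$. Fill any two of the three slots of $\Theta_j$ with unit vectors. What remains is a matrix, indexed by $j$ and the free slot. Let $|\Theta|_*$ be the largest Hilbert–Schmidt norm of such a matrix, and let $\nu(t)=\max_P|\Theta|_*$. Since $\langle SY,Z\rangle$ is the trace of one of these matrices,
$$\|S\|_{\rm op}\le\sqrt n\,\nu.\tag{7.2}$$

**Lemma 7.1.** *Fix a time $t_0$ and a point $p_0$. Put $w=\Omega-\Omega(p_0,t_0)$ and $\tau=t-t_0$. There is a continuous function $\Phi(t)$, locally Lipschitz for $t>t_0$, such that $\Phi(t_0)=\max_P|w|_\vee$ and*
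$$\max_P|w|_\vee\le\Phi,\qquad\sqrt\tau\,\nu\le2\Phi,\qquad\Phi'\le69\,n\,(\varepsilon^2+\Phi^2)\,\Phi.$$

*Proof.* Write $\Omega_{ijk}=\Omega(e_i,e_j,e_k)$, so that $[E_i,E_j]=-\sum_k\Omega_{ijk}E_k$. The divergence terms again cancel in the commutator:
$$[\Box,E_j]=\sum_{i,k}\Omega_{ijk}(E_iE_k+E_kE_i).$$
Differentiating (7.1), we obtain
$$\Box\Theta_j=\sum_i\mathcal A_iE_i\Theta_j+\sum_{i,k}(\Omega_{ijk}+\Omega_{kji})E_i\Theta_k+R_j,$$
$$R_j=\sum_i(E_j\mathcal A_i)\Theta_i+\sum_{i,k}\Omega_{ijk}\mathcal A_i\Theta_k.$$
We claim that
$$|R|_*\le5\sqrt n\,\nu^2+5n\varepsilon^2\nu.\tag{7.3}$$

The operator $\mathcal A_i$ has five terms, each acting on one slot by a matrix of norm at most $\varepsilon$. This bounds the second sum in $R_j$. Up to signs and permutations of slots, each of the five terms in the first sum has the form
$$\sum_{i,a}\Theta'_j(e_i,X,e_a)\,\Theta''_i(e_a,Y,Z),$$
where $\Theta'$ and $\Theta''$ are $\Theta$ with its three slots permuted. There are two cases.

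- Suppose that the free slot is $X$. The matrix $\Theta''_i(e_a,Y,Z)$ has trace norm at most $\sqrt n\,\nu$. Expanding it in singular vectors gives the bound $\sqrt n\,\nu^2$.
- Suppose that the free slot is $Y$; the case of $Z$ is the same. The array $\Theta'_j(e_i,X,e_a)$ has Euclidean norm at most $\sqrt n\,\nu$. The map $Y\mapsto(\Theta''_i(e_a,Y,Z))_{i,a}$ has operator norm at most $\nu$. We get the same bound.

This proves (7.3).

For each choice of the free slot, regard $\psi=(w,\frac12\sqrt\tau\,\Theta)$ as a trilinear form on $U\times\mathfrak g\times\mathfrak g$. Here $U=\mathfrak g\oplus(\mathfrak g\otimes\mathfrak g)$ carries the free slot and the index $j$. Let $\Phi$ be the maximum of $|\psi|_\vee$ over $P$ and the three choices. Only the differential inequality needs proof, and we may assume that $\Phi>0$.

At a maximizing point, $\psi(\cdot,Y,Z)=\Phi\zeta$ for unit vectors $\zeta,Y,Z$. Put $q_i=(E_i\psi)(\cdot,Y,Z)\in U$, and let $z$ be the Hilbert–Schmidt norm of the corresponding matrix of $\Theta$. Then $z\le\nu$. Also $\sum_i|q_i|^2\ge z^2$, because $E_iw=\Theta_i$.

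The first-order terms in $\Box\psi$ act on $E_i\psi$ by one operator in each slot. The sum of the three operator norms is at most $8\varepsilon$. Apply Lemma 3.2 with $k=3$. Take $2a_i^s$ to be the images of $\zeta,Y,Z$ under these operators, and add $q_i/(2\Phi)$ to the first of them. The Laplacian and the first-order terms together are then at most
$$-\sum_i\frac{|q_i|^2}{2\Phi}+2\Phi\sum_i\Bigl(\frac{|q_i|}{4\Phi}+4\varepsilon\Bigr)^2\le-\frac{z^2}{4\Phi}+64n\varepsilon^2\Phi.$$
The time derivative of the weight $\frac12\sqrt\tau$ contributes $z^2/(8\Phi)$. By (7.3), the term $R$ contributes at most
$$\frac{\tau z}{4\Phi}\,|R|_*\le5\sqrt n\,\Phi z+5n\varepsilon^2\Phi\le\frac{z^2}{8\Phi}+50n\Phi^3+5n\varepsilon^2\Phi.$$
Adding the three bounds proves the lemma. ∎

### 7.2 Identification of the limit

The following lemma is a form of the commutator argument of Zassenhaus and Kazhdan–Margulis [KM]. We include the proof to show that its constant is absolute.

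**Lemma 7.2.** *Let $G$ be a connected Lie group with a left-invariant metric such that $|[X,Y]|\le\varepsilon|X||Y|$. Suppose that a discrete subgroup $\Gamma$ satisfies $\operatorname{diam}(\Gamma\backslash G)\le D$. If $\varepsilon D$ is less than a certain absolute constant, then $G$ is nilpotent.*

*Proof.* Rescale so that $\varepsilon=1$, and assume that $\dim G>0$. Let $U*V$ denote the Campbell–Hausdorff product. Its series and the formula for $d\exp$ give three facts on balls of some absolute radius:

- the exponential map is a local diffeomorphism;
- an element at distance $u$ from the identity has a logarithm of norm at most $2u$;
- $\frac12|U-V|\le|U*(-V)|\le2|U-V|$.

Take $Y$ with $|Y|=3D$. Some element of $\Gamma$ has the form $\exp Y\exp(-Z)$ with $|Z|\le2D$. Hence the finite set of nonzero $X$ with $|X|\le10D$ and $\exp X\in\Gamma$ is not empty. Let $X$ be its shortest element.

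The group $\Gamma$ is generated by elements at distance at most $3D$ from the identity. Write such a generator as $\exp Y$ with $|Y|\le6D$. The vector $(e^{\operatorname{ad}_Y}X)*(-X)$ is a logarithm of an element of $\Gamma$, and it is shorter than $X$. So it is zero, and $e^{\operatorname{ad}_Y}X=X$.

Thus $f(g)=\operatorname{Ad}_g^{-1}X$ is a function on $\Gamma\backslash G$, and $E_Yf=-[Y,f]$. A group with a cocompact lattice is unimodular, so the mean value $\bar f$ satisfies $[Y,\bar f]=0$ for all $Y$. Therefore,
$$|E_Yf|\le|Y|\max|f-\bar f|,\qquad\max|f-\bar f|\le D\max|f-\bar f|.$$
It follows that $f$ is constant, which means that $X$ is central.

Since $\exp X\in\Gamma$, both $C=\exp(\mathbb RX)$ and $\Gamma C$ are closed. The image of $\Gamma$ in $G/C$ is closed and countable, hence discrete. The quotient metric satisfies the hypotheses with the same $\varepsilon$ and $D$. Induction on the dimension completes the proof. ∎

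*Proof of Theorem 2.5.* Rescale $\omega$ so that $\operatorname{diam}P=1$. Take $c\le1/2000$, and put
$$\varepsilon_0=c/\sqrt n,\qquad t_k=256k,\qquad b_k=2^{1-k}\varepsilon_0.$$
Fix a point $p_0$. We show by induction that the flow exists up to time $t_k$, and that
$$\max_p|\Omega(p,t_k)-\Omega(p_0,t_k)|_\vee\le b_k,\qquad\varepsilon(t_k)\le\varepsilon_0+2\sum_{j<k}b_j,\qquad\int_0^{t_k}\sqrt n\,\nu\,dt\le128\sqrt n\sum_{j<k}b_j.$$
For $k=0$ this follows from the hypothesis.

Apply Lemma 7.1 with initial time $t_k$. As long as $\Phi\le2b_k$, we have $\varepsilon\le\varepsilon(t_k)+2b_k\le9\varepsilon_0$ and $\Phi\le4\varepsilon_0$. Hence $\Phi'\le69\cdot97\,c^2\,\Phi$. Since $256\cdot69\cdot97\,c^2<\ln2$, the bound $\Phi\le2b_k$ persists. By Proposition 4.2, the flow continues to time $t_{k+1}$, and the second inequality holds for $k+1$.

On this interval, $\nu\le4b_k/\sqrt{t-t_k}$. Integrating gives the third inequality. By (7.2), all lengths have changed since time $0$ by a factor of at most $e^{512c}\le2$. So at time $t_{k+1}$ the diameter is at most $2$, while $\nu\le b_k/4$. This gives the first inequality and completes the induction.

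These bounds also show that $\Omega$ converges exponentially fast to a constant $\Omega_\infty$ with $|\Omega_\infty|_\vee\le9\varepsilon_0$. By Proposition 4.2, the coframes converge smoothly, and the limit has diameter at most $2$.

By (1.1), $-\Omega_\infty$ is a Lie bracket on $\mathbb R^n$, and the limiting coframe solves its Maurer–Cartan equation. Hence $P\cong\Gamma\backslash G$ for the corresponding simply connected group $G$. If $18c$ is less than the constant in Lemma 7.2, then $G$ is nilpotent. ∎

**Open question 7.3.** Can the factor $1/\sqrt n$ in Theorem 2.5 be removed? Unlike in the semisimple case, I have no example showing that it is necessary.
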